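\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\EE{\mathbb{E}}
\newcommand\NN{\mathbb{N}}
\newcommand\PP{\mathbb{P}}
\newcommand\RR{\mathbb{R}}
\newcommand\sE{\mathscr{E}}
\newcommand\sF{\mathscr{F}}
\newcommand\sH{\mathscr{H}}
\newcommand\sI{\mathscr{I}}
\newcommand\sK{\mathscr{K}}
\newcommand\sM{\mathscr{M}}
\newcommand\sX{\mathscr{X}}
\newcommand\eps{\varepsilon}
\newcommand\id{\mathrm{id}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Block structure of upper tails for random hypergraphs]{Finite block structure of upper tails for dense random hypergraphs}
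\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every minimizer of the variational problem for the upper tail of the density of a fixed $3$-uniform hypergraph in a dense Erd\H{o}s--R\'enyi hypergraph is a stochastic block model with finitely many blocks. There is no restriction on the fixed hypergraph, the edge probability, or the size of the deviation. The conclusion also holds in higher uniformity when any two edges share at most two vertices. For an arbitrary uniform hypergraph, we prove that every minimizing hypergraphon depends only on its vertex variables. This extends the variational formula due to Lubetzky and Zhao \cite[Section 5]{LZ} from linear hypergraphs to all hypergraphs, and their replica symmetric phase boundary to all regular hypergraphs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

The large deviation principle of Chatterjee and Varadhan \cite{CV} describes a dense random graph, conditioned to contain too many copies of a fixed subgraph, through the minimizers of an entropy functional. Lubetzky and Zhao \cite{LZ} determined when the minimizer is constant for regular subgraphs. The structure of non-constant minimizers is a basic problem of the subject; we refer to Chatterjee \cite{Chatterjee} for a survey. The first question is whether they are \emph{multipodal}, that is, stochastic block models with finitely many blocks. For constraints on star densities, see Kenyon, Radin, Ren, and Sadun \cite{KRRS1}; for two-block optimizers under slightly oversaturated constraints, see \cite{KRRS2}; and for two-block upper-tail minimizers near the Lubetzky--Zhao boundary, see Lim, Im, Kim, Nam, and Yang \cite{LIKNY}. A recent preprint by Alvarado, Ramon, and Wang \cite{ARW} addresses multipodality for constrained multi-relational graphons. All of these works concern kernels in two variables.

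Less is known for hypergraphs. Lubetzky and Zhao \cite[Section 5]{LZ} treat dense random hypergraphs when the hypergraph being counted is \emph{linear}, meaning that two edges share at most one vertex. For sparse random hypergraphs, see Liu and Zhao \cite{LiuZhao}, Cook, Dembo, and Pham \cite{CDP}, and Cook and Nguyen \cite{CN}. We are not aware of a description of the non-constant minimizers in the dense regime even for the tetrahedron $K_4^{(3)}$.

Two difficulties appear as soon as two edges share a pair of vertices. First, a hypergraph limit carries latent variables on sets of vertices as well as on single vertices \cite{ES}, and the density of a non-linear hypergraph detects them. Thus a minimizer might consist of triples planted on the triangles of a hidden quasirandom graph. Second, each pair of vertices solves a non-convex optimization problem of its own, which may have a phase transition. Thus a minimizer might have a continuum of vertex types, with pairs changing phase along a curve. In this article we exclude both possibilities for every $3$-uniform hypergraph.

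We state the theorem on latent variables in Section \ref{subsec:intro_vertex}, the finiteness theorem in Section \ref{subsec:intro_finite}, and their probabilistic consequences in Section \ref{subsec:intro_prob}.

\subsection{Reduction to vertex variables for arbitrary uniform hypergraphs}
\label{subsec:intro_vertex}

Let $r\geq 3$. An \emph{$r$-graph} is a simple $r$-uniform hypergraph. For finite $r$-graphs $H$ and $G$, let $t(H,G)$ be the probability that a uniformly random map $V(H)\to V(G)$ sends every edge onto an edge. Throughout the article, we fix a finite $r$-graph $H$ with $m\geq 1$ edges and constants
\[
p\in(0,1)\quad\text{and}\quad\lambda\in(p^m,1).
\]
Let $G_{n,p}$ be the random $r$-graph on $[n]=\{1,\ldots,n\}$ whose edges are present independently with probability $p$. The \emph{upper-tail event} is
\[
\sE_n:=\{t(H,G_{n,p})\geq\lambda\}.
\]

\begin{defn}[Hypergraphons, kernels, and block models]
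\label{defn:hypergraphon}
(Compare Elek and Szegedy \cite{ES}.)
Let $(X,\rho)$ be a standard probability space. Attach independent random variables $\xi_S$ to the sets $S\subset\NN$ with $1\leq|S|\leq r-1$. The \emph{vertex variables} $\xi_v=\xi_{\{v\}}$ have law $\rho$, and the other variables are uniform on $[0,1)$. For an $r$-set $e$, let $\xi[e]$ be the family of those $\xi_S$ with $S\subset e$. A \emph{hypergraphon} over $(X,\rho)$ is a measurable function $W$ of $\xi[e]$, with values in $[0,1]$, that is invariant under permutations of $e$. It may therefore be evaluated on any $r$-set, and we put
\[
t(H,W):=\EE\prod_{e\in E(H)}W(\xi[e]).
\]
We call $W$ a \emph{kernel} if it depends only on the vertex variables. A kernel is a \emph{block model} if there is a finite measurable partition $X=X_1\cup\cdots\cup X_k$ such that $W$ is constant on each product $X_{i_1}\times\cdots\times X_{i_r}$. Both properties are understood up to null sets.
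\end{defn}

Define
\[
I(s):=s\log\frac{s}{p}+(1-s)\log\frac{1-s}{1-p}
\quad\text{and}\quad
\sI(W):=\EE\, I(W(\xi[e])).
\]
The upper-tail variational problem is
\begin{equation}
\label{eq:problem}
\phi:=\inf\{\sI(W): W\text{ is a hypergraphon with }t(H,W)\geq\lambda\}.
\end{equation}
The infimum is attained, and the minimizers describe $G_{n,p}$ conditioned on $\sE_n$; see Proposition \ref{prop:LDP}.

\begin{mainthm}[Upper-tail minimizers are ordered kernels]
\label{thm:kernel}
Let $H$ be any $r$-graph with at least one edge and let $W$ be a minimizer of \eqref{eq:problem} over $(X,\rho)$. Then there are a bounded measurable function $\tau:X\to\RR$ and a symmetric measurable function $U:\RR^r\to[0,1]$ such that
\[
W=U(\tau(\xi_1),\ldots,\tau(\xi_r))\quad\text{almost surely}.
\]
Moreover, for $x,x'$ outside a null subset of $X$, the inequality $\tau(x')\leq\tau(x)$ implies $W(x',\cdot)\leq W(x,\cdot)$ almost everywhere.
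\end{mainthm}

\begin{rmk}[Comparison with results on threshold hypergraphs]
Blekherman and Patel \cite{BP} use a shifting argument to show that the maximum of $t(H,G)$ at a given edge density is approached by threshold hypergraphs, whose links are nested. Theorem \ref{thm:kernel} is an entropic counterpart of their result that applies to every optimizer.
\end{rmk}

\subsection{Finiteness of the number of blocks}
\label{subsec:intro_finite}

Our principal result asserts that the function $\tau$ takes only finitely many values.

\begin{mainthm}[Upper-tail minimizers are block models]
\label{thm:finite}
Assume that
\begin{equation}
\label{eq:intersection}
|e\cap e'|\leq 2\quad\text{for all distinct }e,e'\in E(H).
\end{equation}
Then, for every $p\in(0,1)$ and $\lambda\in(p^m,1)$, every minimizer of \eqref{eq:problem} is a block model. In particular, this holds for every $3$-graph $H$ with at least one edge.
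\end{mainthm}

\begin{rmk}[On the hypothesis of Theorem \ref{thm:finite}]
Condition \eqref{eq:intersection} is automatic when $r=3$, and it holds for linear hypergraphs of any uniformity. We do not know whether it can be omitted when $r\geq4$. Our method controls phase transitions of pairs of vertices, but not those of larger sets. It gives no explicit bound on the number of blocks.
\end{rmk}

\begin{rmk}[Method of proof and relation to earlier finiteness arguments]
\label{rmk:method}
The link of almost every vertex maximizes a functional $\Phi$, the analogue of the \emph{worth} of a column of a graphon used by Radin and Sadun \cite{RS}. Supermodularity, in the sense of Topkis \cite{Topkis}, and a strong comparison principle show that the maximizers of $\Phi$ form a compact, totally ordered set. At a non-isolated point of that set where the Hessian is Fredholm, a Lyapunov--Schmidt reduction can be used to produce an analytic arc of maximizers, and such an arc cannot end at a point of the same kind. This is the mechanism behind the finiteness theorems for area-minimizing surfaces due to Tomi \cite{Tomi} and Morgan \cite{Morgan}. Analyticity in one variable also underlies the finiteness theorem in \cite{KRRS1}.

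For non-linear $H$, the Hessian contains partial integral operators, which need not be compact. The main work is to prove the Fredholm property nevertheless. Varying the masses of the vertex types yields a positive semidefinite kernel on the set of types that occur, as in the work of Finster and Schiefeneder \cite{FS} on minimizing measures. Together with supermodularity, this gives a spectral gap for the partial integral operators. The arc of maximizers may leave the set of types that occur, and mass cannot be removed from a type that is absent. We retain the gap along the arc by analytically continuing a Hilbert space factorization of the kernel.
\end{rmk}

\subsection{Upper tails and conditional structure of random hypergraphs}
\label{subsec:intro_prob}

\begin{maincor}[Rate function and conditional structure]
\label{cor:structure}
For every $r$-graph $H$ with at least one edge,
\begin{equation}
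\label{eq:rate}
\lim_{n\to\infty}-\binom nr^{-1}\log\PP(\sE_n)
=\min\{\sI(U): U\text{ is a kernel with }t(H,U)\geq\lambda\}.
\end{equation}
If $H$ obeys \eqref{eq:intersection}, then for every $\eps>0$ and all finite $r$-graphs $H_1,\ldots,H_l$ there are block models $U_1,\ldots,U_N$, each minimizing \eqref{eq:problem}, such that
\[
\lim_{n\to\infty}\PP\Big(\min_{i\leq N}\max_{j\leq l}|t(H_j,G_{n,p})-t(H_j,U_i)|<\eps\ \Big|\ \sE_n\Big)=1.
\]
\end{maincor}

\begin{maincor}[Replica symmetric phase for regular hypergraphs]
\label{cor:regular}
Suppose that every vertex of $H$ lies in exactly $d\geq2$ edges, and write $\lambda=q^m$ with $q\in(p,1)$. The limit in \eqref{eq:rate} equals $I(q)$ if and only if the point $(q^d,I(q))$ lies on the convex minorant of the function $[0,1]\ni x\mapsto I(x^{1/d})$.
\end{maincor}

\begin{rmk}[Previous versions of Corollaries \ref{cor:structure} and \ref{cor:regular}]
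For linear $H$, formula \eqref{eq:rate} and Corollary \ref{cor:regular} are due to Lubetzky and Zhao \cite[Section 5]{LZ}. We follow their use of the generalized H\"older inequality in one direction of Corollary \ref{cor:regular}. The theory of nonlinear large deviations \cite{CD,CDP,LiuZhao} expresses upper-tail rates through a different variational problem, over weighted hypergraphs on $n$ vertices.
\end{rmk}

\subsection{Outline of the article}
Section \ref{subsec:prelim} contains three elementary lemmas, and Section \ref{subsec:LDP} relates \eqref{eq:problem} to random hypergraphs. We prove Theorem \ref{thm:kernel} and Corollary \ref{cor:regular} in Section \ref{subsec:links}. Section \ref{subsec:pairs} treats pairs of vertices and the second variation, and Section \ref{subsec:Fredholm} establishes the Fredholm property. The continuation argument in Section \ref{subsec:continuation} yields Theorem \ref{thm:finite} and Corollary \ref{cor:structure}.

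\subsection{Notation and conventions}
Inequalities between measurable functions hold almost everywhere. An integral with no specified measure is taken with respect to the relevant product probability measure, and $\|\cdot\|_s$ is the $L^s$ norm. Once a minimizer $W$ is fixed, the positive constants $c$ and $C$ depend only on $H$, $p$, and $W$ unless we indicate otherwise; their values may change between occurrences. An \emph{ordered edge} is a tuple $\mathbf v=(v_1,\ldots,v_r)$ enumerating an edge $e(\mathbf v)$ of $H$. For a function $N$ of two real variables and $a\neq a'$, $b\neq b'$, we write
\[
N[a,a';b,b']:=\frac{N(a,b)-N(a,b')-N(a',b)+N(a',b')}{(a-a')(b-b')}.
\]
Analytic means real analytic. For the analytic inverse and implicit function theorems on Banach spaces, see Deimling \cite[Section 15]{Deimling}.

\section{Structure of upper-tail minimizers}
\label{sec:proofs}

We prove the results of Section \ref{sec:intro} by studying, in turn, the optimization problems solved by one vertex and by a pair of vertices. Hypothesis \eqref{eq:intersection} is not used until Section \ref{subsec:pairs}.

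\subsection{Preliminaries on products, positive operators, and analytic kernels}
\label{subsec:prelim}

\begin{lem}[Supermodularity of products]
\label{lem:product}
Let $\Pi(x)=x_1\cdots x_m$. For $x,y\in[p,1]^m$ and any indices $i,j$,
\[
\Pi(x\vee y)+\Pi(x\wedge y)-\Pi(x)-\Pi(y)\geq p^{m-2}(x_i-y_i)_+(y_j-x_j)_+,
\]
where $\vee$ and $\wedge$ denote the coordinatewise maximum and minimum.
\end{lem}

\begin{proof}
With $A=\{k:x_k>y_k\}$, the left-hand side equals
\[
\Big(\prod_{k\in A}x_k-\prod_{k\in A}y_k\Big)\Big(\prod_{k\notin A}y_k-\prod_{k\notin A}x_k\Big)\geq0.
\]
The right-hand side vanishes unless $i\in A$ and $j\notin A$. In that case the two factors are at least $p^{|A|-1}(x_i-y_i)$ and $p^{m-|A|-1}(y_j-x_j)$.
\end{proof}

\begin{lem}[Spectral gap for positive integral operators]
\label{lem:Schur}
Let $L$ be an integral operator on a probability space whose kernel is symmetric with values in $[0,C_0]$. Let $w$ be a function with $C_0^{-1}\leq w\leq C_0$, and let $R$ be the norm of $w^{1/2}Lw^{1/2}$ on $L^2$.
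\begin{enumerate}
\item\label{item:Schur1} If a bounded function $\psi\geq0$ obeys $\psi\geq wL\psi+c_1$ and $\int\psi\leq C_1$, with $c_1>0$, then $R\leq1-c$ for a constant $c=c(C_0,c_1,C_1)>0$.
\item\label{item:Schur2} If $R<1$, then $\id-wL$ is invertible on $L^\infty$. Its inverse is the sum of $\id$ and an integral operator whose kernel takes values in $[0,C/(1-R)]$, where $C=C(C_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
In Item \eqref{item:Schur1}, we have $wL\psi\leq C_0^2C_1$, and so $\psi\geq(1+\delta)wL\psi$ with $\delta=c_1/(C_0^2C_1)$. Schur's test with the positive function $w^{-1/2}\psi$ gives $R\leq(1+\delta)^{-1}$. For Item \eqref{item:Schur2}, write
\[
(wL)^k=wLw^{1/2}\,(w^{1/2}Lw^{1/2})^{k-2}\,w^{1/2}L,\quad k\geq2.
\]
The kernel of this operator is nonnegative, and it is at most $CR^{k-2}$ by the Cauchy--Schwarz inequality. Now sum the Neumann series.
\end{proof}

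The next lemma is a version of a classical property of analytic positive semidefinite kernels.

\begin{lem}[Analytic extension of a Hilbert space factorization]
\label{lem:Gram}
Let $A\subset\RR$ accumulate at $a_0$, and let $h:A\to\sH$ be a map into a real Hilbert space. Suppose that $\langle h(a),h(b)\rangle=N(a,b)$ for all $a,b\in A$ near $a_0$, where $N$ is analytic near $(a_0,a_0)$. Then there is an analytic map $\hat h$ from a neighborhood of $a_0$ into $\sH$ that agrees with $h$ on $A$ near $a_0$ and obeys $\langle\hat h(a),\hat h(b)\rangle=N(a,b)$ near $(a_0,a_0)$.
\end{lem}

\begin{proof}
Take $a_0=0$. Choose $\delta>0$ such that $N$ is holomorphic near the closed bidisc of radius $2\delta$ and the assumed identity holds on $A\cap(-\delta,\delta)$. An inner product of two divided differences of $h$ is a divided difference of $N$ in both variables. Hence Cauchy's formula gives
\begin{equation}
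\label{eq:divided}
\|h[s_0,\ldots,s_k]\|\leq C\delta^{-k}
\end{equation}
for distinct nodes in $A\cap(-\delta,\delta)$, with $C$ independent of $k$. Choose distinct $s_n\in A$ tending to $0$. For fixed $k$, the inner product of $h[s_n,\ldots,s_{n+k}]$ and $h[s_l,\ldots,s_{l+k}]$ tends to the Taylor coefficient of $a^kb^k$ in $N$ as $n,l\to\infty$. These vectors therefore form a Cauchy sequence, whose limit $h_k$ has norm at most $C\delta^{-k}$.

For $a\in A$ with $|a|<\delta$, apply Newton's interpolation formula with nodes $s_n,\ldots,s_{n+k-1}$, bound the remainder by \eqref{eq:divided}, and let $n\to\infty$. This gives
\[
\Big\|h(a)-\sum_{j<k}h_ja^j\Big\|\leq C(|a|/\delta)^k.
\]
Thus $\hat h(a):=\sum_jh_ja^j$ extends $h$. The identity for $\hat h$ follows from the identity theorem, applied in each variable separately.
\end{proof}

\subsection{The variational formula for upper tails}
\label{subsec:LDP}

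Given a hypergraphon $W$ and $n\leq\infty$, let $G(n,W)$ be the random $r$-graph on $n$ vertices in which, conditionally on the variables $\xi_S$, the edges $e$ are present independently with probabilities $W(\xi[e])$. The Aldous--Hoover theorem \cite[Theorem 7.22]{Kallenberg} says that every exchangeable random $r$-graph on $\NN$ has the law of $G(\infty,W_\omega)$. Here $W_\omega$ is a jointly measurable family of hypergraphons over $[0,1)$ and $\omega$ is an independent uniform variable. The following proposition uses standard entropy arguments, which we include for completeness.

\begin{prop}[Variational formula over hypergraphons]
\label{prop:LDP}
The infimum in \eqref{eq:problem} is attained, and $-\binom nr^{-1}\log\PP(\sE_n)\to\phi$. Let $G_n$ have the law of $G_{n,p}$ conditioned on $\sE_n$. Then every subsequence has a further subsequence along which the densities $t(H',G_n)$, for all finite $r$-graphs $H'$, converge jointly in law to $t(H',W_\omega)$, where $W_\omega$ is almost surely a minimizer.
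\end{prop}

\begin{proof}
Let $P_n$ be the law of $G_{n,p}$ and let $\KL$ denote relative entropy. Suppose that $t(H,W)>\lambda$, and let $Q_n$ be the law of $G(n,W)$. Convexity gives $\KL(Q_n\|P_n)\leq\binom nr\sI(W)$. The variable $t(H,G(n,W))$ has mean $t(H,W)+O(1/n)$ and variance $O(1/n)$, so $Q_n(\sE_n)\to1$. The inequality $-Q_n(\sE_n)\log P_n(\sE_n)\leq\KL(Q_n\|P_n)+\log2$ now bounds the upper limit of the rate by $\sI(W)$. If $t(H,W)=\lambda$, we apply this bound to $W+\eps(1-W)$, whose density is at least $\lambda+\eps^m(1-\lambda)$, and let $\eps\to0$. Hence
\begin{equation}
\label{eq:limsup}
\limsup_{n\to\infty}-\binom nr^{-1}\log\PP(\sE_n)\leq\phi.
\end{equation}

The law $\mu_n$ of $G_n$ is exchangeable, and $\KL(\mu_n\|P_n)=-\log\PP(\sE_n)$. Since $P_n$ is a product measure, Shearer's entropy inequality, applied to all $k$-subsets of $[n]$, gives
\begin{equation}
\label{eq:Shearer}
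\binom kr^{-1}\KL(\mu_n|_{[k]}\,\|\,P_k)\leq-\binom nr^{-1}\log\PP(\sE_n),\quad r\leq k\leq n.
\end{equation}
Pass to a subsequence along which every restriction $\mu_n|_{[k]}$ converges. The limits define the law $\mu$ of some $G(\infty,W_\omega)$, and $\EE\,t(H',G_n)\to\EE\,t(H',W_\omega)$ for every $H'$. A product of densities is the density of a disjoint union, so the densities converge jointly in law. In particular, $t(H,W_\omega)\geq\lambda$ almost surely.

Let $W^{(j)}$ be the conditional expectation of $W_\omega(\xi[e])$ given the first $j$ binary digits of $\omega$ and of all variables $\xi_S$. The digits attached to $\omega$ and to subsets of $[k]$ have total Shannon entropy $O(jk^{r-1})$. Conditioning on them and using subadditivity of entropy over the edges, we obtain
\[
\KL(\mu|_{[k]}\,\|\,P_k)\geq\binom kr\EE\,I(W^{(j)})-O(jk^{r-1}).
\]
Let $n$, then $k$, and then $j$ tend to infinity. By \eqref{eq:Shearer} and martingale convergence, $\EE\,\sI(W_\omega)$ is at most the lower limit of the rate along the subsequence. Since $\sI(W_\omega)\geq\phi$ almost surely, all assertions follow from \eqref{eq:limsup}.
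\end{proof}

\subsection{Optimal links and reduction to vertex variables}
\label{subsec:links}

If the edges of $H$ are pairwise disjoint, then $t(H,W)=(\EE W)^m$, and Jensen's inequality shows that every minimizer is constant. Theorems \ref{thm:kernel} and \ref{thm:finite} are then immediate. \emph{We assume from now on that two distinct edges of $H$ intersect}, and we fix a minimizer $W$.

\begin{lem}[Lagrange multiplier]
\label{lem:multiplier}
We have $p\leq W<1$ and $t(H,W)=\lambda$. There is a constant $\beta>0$ with the following property. Let $W_\eps$ be hypergraphons, possibly over other spaces, such that $(W_\eps(\xi[e]))_{e\in E(H)}$ converges in law to $(W(\xi[e]))_{e\in E(H)}$ as $\eps\to0$. If $\eta_\eps:=t(H,W_\eps)-\lambda$, then
\begin{equation}
\label{eq:multiplier}
\beta\eta_\eps-\big(\sI(W_\eps)-\sI(W)\big)\leq o(1)\,|\eta_\eps|.
\end{equation}
\end{lem}

\begin{proof}
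Comparison with $W\vee p$ gives $W\geq p$. Since $\lambda>p^m$, the function $W$ is not identically $p$, and comparison with $(1-\eps)W+\eps p$ gives $t(H,W)=\lambda$. Since $\lambda<1$, the event $\{W\leq1-\delta\}$ has positive probability for some $\delta>0$. For large $C$ and small $\eps$, the hypergraphon
\[
W-\eps1_{\{W=1\}}+C\eps1_{\{W\leq1-\delta\}}
\]
obeys the constraint. Its entropy is $\sI(W)-\PP(W=1)\,\eps\log(1/\eps)+O(\eps)$, so $\PP(W=1)=0$.

Put $W_0=W$. For $|s|\leq1/2$, let $i_\eps(s)$ and $j_\eps(s)$ be the values of $\sI$ and $t(H,\cdot)$ at $W_\eps+sW_\eps(1-W_\eps)$. The function $x(1-x)I'(x+sx(1-x))$ extends continuously to $[0,1]\times[-1/2,1/2]$. Hence $i_\eps'\to i_0'$ and $j_\eps'\to j_0'$ uniformly. Both $i_0'(0)$ and $j_0'(0)$ are positive, and we set $\beta=i_0'(0)/j_0'(0)$. For small $\eps$, the equation $j_\eps(s_\eps)=\lambda$ has a solution $s_\eps=-(1+o(1))\eta_\eps/j_0'(0)$. Minimality gives
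\[
\sI(W)\leq i_\eps(s_\eps)=\sI(W_\eps)-(\beta+o(1))\eta_\eps.\qedhere
\]
\end{proof}

\begin{defn}[Links and the link functional]
Let $u$ be a vertex of an $r$-set $e$. A \emph{link} is a measurable function $g$, with values in $[0,1]$, of the variables in $\xi[e]$ other than $\xi_u$, which is invariant under permutations of $e\setminus\{u\}$. We denote its value by $g(e,u)$. Fixing $\xi_u=x$ in $W$ gives a link $W_x$. We define
\[
T(g):=\sum_{u\in V(H)}\EE\prod_{e\ni u}g(e,u)\prod_{e\not\ni u}W(\xi[e]),
\qquad
\Phi(g):=\beta T(g)-r\,\EE\,I(g),
\]
where the products run over edges of $H$. A link is \emph{optimal} if it maximizes $\Phi$ among all links.
\end{defn}

\begin{lem}[Optimality of the links of a minimizer]
\label{lem:optimal}
For almost every $x\in X$, the link $W_x$ is optimal.
\end{lem}

\begin{proof}
Let $g$ be a link. Adjoin to $X$ a point $*$ of mass $\eps$ and multiply $\rho$ by $1-\eps$. Define $W_\eps$ to be $W$ when no vertex variable equals $*$, to be $g(e,u)$ when only $\xi_u$ does, and to be $p$ otherwise. Then
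\begin{align*}
t(H,W_\eps)-\lambda&=\eps\big(T(g)-|V(H)|\lambda\big)+O(\eps^2),\\
\sI(W_\eps)-\sI(W)&=\eps r\big(\EE\,I(g)-\sI(W)\big)+O(\eps^2).
\end{align*}
By \eqref{eq:multiplier}, $\Phi(g)\leq\beta|V(H)|\lambda-r\sI(W)=\int\Phi(W_x)\,d\rho(x)$. Thus the mean of $\Phi(W_x)$ equals $\sup\Phi$.
\end{proof}

An optimal link obeys $g\geq p$, by comparison with $g\vee p$, and $g<1$, because $I'(1)=\infty$. Its Euler--Lagrange equation is
\begin{equation}
\label{eq:EL_link}
I'(g)=\beta D(g),
\end{equation}
where
\[
D(g):=\frac1{r!}\sum_{\mathbf v}\EE\Big[\prod_{e'\ni v_1,\ e'\neq e(\mathbf v)}g(e',v_1)\prod_{e'\not\ni v_1}W(\xi[e'])\ \Big|\ \xi[e(\mathbf v)]\Big].
\]
The sum runs over the ordered edges, and each term is transported to the $r$-set $[r]$, with distinguished vertex $1$, by $v_i\mapsto i$. Since $0\leq D(g)\leq m$, every optimal link takes values in $[p,\bar p]$, where $\bar p<1$ is defined by $I'(\bar p)=\beta m$.

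\begin{lem}[Strong comparison of optimal links]
\label{lem:comparison}
Any two optimal links $g,g'$ are comparable. If $g\geq g'$, then
\begin{equation}
\label{eq:comparison}
g-g'\geq c\,\EE(g-g').
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $\varphi:=g-g'\geq0$. Choose distinct edges $e,e'$ of $H$ with a common vertex, and put $k=|e\cap e'|\leq r-1$. For $1\in J\subset[r]$, let $\sF_J$ be generated by the variables $\xi_S$ with $S\subset J$ and $S\neq\{1\}$. Subtract the equations \eqref{eq:EL_link}, and retain only the ordered edges that enumerate $e$ and start at a vertex of $e\cap e'$, and in these only the increment of the factor $e'$. All factors are at least $p$, and $I''$ is bounded on $[p,\bar p]$. By the symmetry of $\varphi$, we obtain
\begin{equation}
\label{eq:conditional}
\varphi\geq c\,\EE[\varphi\mid\sF_J]\quad\text{whenever }1\in J\subset[r]\text{ and }|J|=k.
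\end{equation}
By independence, conditioning on $\sF_J$ and then on $\sF_{J'}$ is the same as conditioning on $\sF_{J\cap J'}$. The sets $J$ in \eqref{eq:conditional} have intersection $\{1\}$, and $\sF_{\{1\}}$ is trivial. Iterating \eqref{eq:conditional} therefore gives \eqref{eq:comparison}.

For arbitrary optimal links, Lemma \ref{lem:product} yields
\[
\Phi(g\vee g')+\Phi(g\wedge g')\geq\Phi(g)+\Phi(g'),
\]
so $g\vee g'$ is optimal. By \eqref{eq:comparison}, the function $g\vee g'-g'$ is either zero almost surely or positive almost surely. Accordingly, $g\leq g'$ or $g>g'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
Let $\sigma(s)=2s\bmod1$. Given an optimal link $g$, define $g^\sigma$ by replacing $\xi_S$ with $\sigma(\xi_S)$ for every $S$ with $u\in S$ and $|S|\geq2$. In the term of $T(g)$ indexed by $u$, these variables occur only in edges containing $u$. Hence $\Phi(g^\sigma)=\Phi(g)$. The links $g^\sigma$ and $g$ are comparable by Lemma \ref{lem:comparison} and have the same mean, so they are equal. Any finite product of copies of $\sigma$ is ergodic. By Fubini's theorem, $g$ does not depend on the variables in question.

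Apply this to the links $W_x$, using Lemma \ref{lem:optimal}, with each vertex of the $r$-set in the role of $u$. It follows that $W$ is a kernel. For optimal links $g\geq g'$, we have
\begin{equation}
\label{eq:T}
c\,\EE(g-g')\leq T(g)-T(g')\leq C\,\EE(g-g').
\end{equation}
Put $\tau(x):=T(W_x)$. Outside a null set, $W_x\in L^1$ is an increasing Lipschitz function of $\tau(x)$. Thus $W$ depends on its first variable only through $\tau$, and by symmetry the same holds for every variable.
\end{proof}

Formula \eqref{eq:rate} follows from Theorem \ref{thm:kernel} and Proposition \ref{prop:LDP}.

\begin{proof}[Proof of Corollary \ref{cor:regular}]
The point lies on the convex minorant exactly when there is $\mu\in\RR$ with
\begin{equation}
\label{eq:support}
I(s)\geq I(q)+\mu(s^d-q^d),\quad\forall\,s\in[0,1].
\end{equation}
Such a $\mu$ is positive, since $I'(q)>0$. For a kernel $U$, Finner's generalized H\"older inequality \cite{Finner} gives $t(H,U)\leq(\int U^d)^{m/d}$. Thus $t(H,U)\geq q^m$ and \eqref{eq:support} imply $\sI(U)\geq I(q)$, and the constant $q$ attains the minimum in \eqref{eq:rate}. Conversely, suppose that the constant $q$ is a minimizer. Lemma \ref{lem:optimal}, applied with constant links as competitors, shows that $s=q$ maximizes $\beta|V(H)|q^{m-d}s^d-rI(s)$. This is \eqref{eq:support}.
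\end{proof}

\subsection{The pair functional and the second variation}
\label{subsec:pairs}

\emph{For the rest of the article, we assume \eqref{eq:intersection}.} By Theorem \ref{thm:kernel}, we may replace $\rho$ by its image under $\tau$, replace $X$ by the support of that image, and replace $W$ by $U$. The result is again a minimizer, with the same $\beta$. Now $X\subset\RR$ is compact, $\rho$ has full support, and $T(W_y)=y$ for almost every $y$. We must prove that $X$ is finite, and \emph{we suppose that it is infinite}.

Since $W$ is now a kernel, we may apply $\sigma$ to all variables $\xi_S$ with $|S|\geq2$ in the proof of Theorem \ref{thm:kernel}. Hence every optimal link is a symmetric function on $X^{r-1}$. Let $\Lambda\subset\RR$ be the set of values of $T$ on optimal links, and let $g_a$ be the unique optimal link with $T(g_a)=a$. By \eqref{eq:comparison} and \eqref{eq:T},
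\begin{equation}
\label{eq:biLip}
g_a-g_{a'}\geq c(a-a')\quad\text{and}\quad\|g_a-g_{a'}\|_1\leq C(a-a'),\quad\forall\,a'\leq a\text{ in }\Lambda.
\end{equation}
The functionals $T$ and $\Phi$ are bounded and continuous in $L^1$, so $\Lambda$ is compact. We have $W_y=g_y$ for almost every $y$, and therefore $X\subset\Lambda$.

Let $Z=X^{r-2}$, let $f:Z\to[0,1]$ be symmetric and measurable, and let $a,b\in\Lambda$. For distinct $u,v\in V(H)$ and $e\in E(H)$, define a function of $(x_i)_{i\in e\setminus\{u,v\}}$ by
\[
k_e^{uv}:=\begin{cases}
f&\text{if }u,v\in e,\\
g_a&\text{if }u\in e\text{ and }v\notin e,\\
g_b&\text{if }u\notin e\text{ and }v\in e,\\
W&\text{if }u,v\notin e.
\end{cases}
\]

\begin{defn}[Pair functional]
We set
\begin{align*}
\Psi(a,b,f)&:=\beta\sum_{u\neq v}\int\prod_{e\in E(H)}k_e^{uv}-r(r-1)\int I(f),\\
K(a,b)&:=\sup_f\Psi(a,b,f),
\end{align*}
where the sum runs over ordered pairs of vertices of $H$.
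\end{defn}

Both functions are symmetric in $a,b$, and $K$ is Lipschitz on $\Lambda\times\Lambda$ by \eqref{eq:biLip}. By \eqref{eq:intersection}, the copies of $f$ in each product depend on disjoint sets of variables. The polynomial part of $\Psi$ is therefore weak-$*$ continuous in $f$. As $I$ is convex, the supremum is attained. Exactly as for links, a maximizer takes values in $[p,\bar p]$ and solves
\begin{equation}
\label{eq:EL_pair}
I'(f)=\beta F(a,b,f),\qquad
F(a,b,f)(z):=\frac1{r!}\sum_{\mathbf v}\int\prod_{e'\neq e(\mathbf v)}k_{e'}^{v_1v_2},
\end{equation}
where $(x_{v_3},\ldots,x_{v_r})=z$ is held fixed in each integral. Every solution of \eqref{eq:EL_pair} takes values in $[p,\bar p]$. No copy of $f$ in $F$ involves the fixed variables, so solutions $f,f'$ at $(a,b)$ and $(a',b')$ obey
\begin{equation}
\label{eq:upgrade}
\|f-f'\|_\infty\leq C\big(\|f-f'\|_1+\|g_a-g_{a'}\|_\infty+\|g_b-g_{b'}\|_\infty\big).
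\end{equation}

The derivative $L_{a,b,f}:=\beta\,\partial_fF(a,b,f)$ is the integral operator on $Z$ with kernel
\[
\frac{\beta}{r!\,(r-2)!}\sum_{\mathbf v,\mathbf v'}\int\prod_{e''\neq e(\mathbf v),\,e(\mathbf v')}k_{e''}^{v_1v_2}.
\]
Here $\mathbf v,\mathbf v'$ enumerate distinct edges and have the same first two entries, and the variables at their remaining entries are fixed to be $z$ and $z'$. This kernel is nonnegative, uniformly bounded, and symmetric in $z,z'$. It is also invariant under permutations of the coordinates of $z$ or of $z'$. For $p\leq f\leq\bar p$, put
\[
w_f:=f(1-f)=1/I''(f),\qquad
R(a,b,f):=\big\|w_f^{1/2}L_{a,b,f}\,w_f^{1/2}\big\|_{L^2\to L^2}.
\]
The kernel depends continuously in $L^2(Z\times Z)$ on $(a,b,f)\in\Lambda\times\Lambda\times L^1(Z)$, so $R$ is continuous in the same topology.

\begin{lem}[Optimality of slices]
\label{lem:slices}
For every $a\in\Lambda$, the slice $g_a(y,\cdot)$ maximizes $\Psi(a,y,\cdot)$ for almost every $y\in X$.
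\end{lem}

\begin{proof}
Fix $f$ and a Borel set $Y\subset X$. Call a vertex $v\neq u$ \emph{marked} if $\xi_v\in Y$ and $\xi_{\{u,v\}}<\eps$. Define a link $g$ as follows. If $e\setminus\{u\}$ has no marked vertex, then $g=g_a$. If it has exactly one, then $g$ is $f$ evaluated at the other $r-2$ vertex variables. Otherwise $g=p$. Since $W_y=g_y$ almost everywhere,
\[
\Phi(g)-\Phi(g_a)=\eps\int_Y\big(\Psi(a,y,f)-\Psi(a,y,g_a(y,\cdot))\big)\,d\rho(y)+O(\eps^2).
\]
The left-hand side is nonpositive. Let $Y$ be arbitrary and let $f$ range over a countable $L^1$-dense set.
\end{proof}

For every $(a,y)\in\Lambda\times X$, we choose a maximizer $f_{a,y}$ of $\Psi(a,y,\cdot)$. We do this so that, for each $a$, we have $f_{a,y}=g_a(y,\cdot)$ for almost every $y$.

\begin{lem}[Quantitative supermodularity for pairs]
\label{lem:pair_super}
The function $f_{a,y}$ is nondecreasing in $a$ and in $y$. For $a'<a$ in $\Lambda$ and $y'<y$ in $X$,
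\begin{equation}
\label{eq:pair_super}
K[a,a';y,y']\geq c\int(f_{a,y'}-f_{a',y})_+\geq0.
\end{equation}
\end{lem}

\begin{proof}
Let $a'\leq a$ and $b'<b$ lie in $\Lambda$, and let $f_1,f_2$ be any maximizers at $(a,b')$ and $(a',b)$. Choose distinct edges $e,e'$ with a common vertex $v$, and choose $u\in e\setminus e'$. Apply Lemma \ref{lem:product} to each product in $\Psi$. In the product indexed by $(u,v)$, use the indices $e,e'$ together with \eqref{eq:biLip}. The entropy terms cancel, and we find that
\begin{align*}
K(a,b)+K(a',b')&\geq\Psi(a,b,f_1\vee f_2)+\Psi(a',b',f_1\wedge f_2)\\
&\geq K(a,b')+K(a',b)+c(b-b')\int(f_1-f_2)_+.
\end{align*}
This proves \eqref{eq:pair_super}. Taking $a=a'$ gives $f_1\leq f_2$, which is monotonicity in the second variable. Monotonicity in the first follows from the symmetry of $\Psi$.
\end{proof}

We write $K(\nu,\nu')=\iint K\,d\nu\,d\nu'$ for signed measures, and we identify a point with its Dirac measure. For $a\in\RR$, let $\pi_a$ be the unique signed measure on $X$ of mass $1$ and first moment $a$ whose density with respect to $\rho$ is an affine function. It depends affinely on $a$. Define
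\[
Q(a,b):=K(\pi_a,b)+K(a,\pi_b)-K(\pi_a,\pi_b),\quad a,b\in\Lambda.
\]
Each term is affine in one variable, with coefficients that are Lipschitz in the other. Consequently,
\begin{equation}
\label{eq:Q}
|Q[a,a';b,b']|\leq C\quad\text{on }\Lambda.
\end{equation}

\begin{lem}[Hilbert space factorization from the second variation]
\label{lem:second}
There are a real Hilbert space $\sH$ and a Lipschitz map $h:X\to\sH$ such that
\begin{equation}
\label{eq:factor}
Q(x,y)-K(x,y)=\langle h(x),h(y)\rangle,\quad\forall\,x,y\in X.
\end{equation}
\end{lem}

\begin{proof}
Let $\nu$ be a signed measure on $X$ with bounded density and $\int d\nu=\int y\,d\nu=0$. Let $W_\eps$ be the kernel $W$ over $(X,\rho+\eps\nu)$. Since $T(W_y)=y$, we have $\eta_\eps=O(\eps^2)$. The left-hand side of \eqref{eq:multiplier} equals
\[
\eps\int\Phi(W_y)\,d\nu(y)+\frac{\eps^2}2\iint\Psi(x,y,W(x,y,\cdot))\,d\nu(x)\,d\nu(y)+O(\eps^3).
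\]
The first integral vanishes by Lemma \ref{lem:optimal}, and the second is $K(\nu,\nu)$ by Lemma \ref{lem:slices}. Thus $K(\nu,\nu)\leq0$.

This inequality extends to every finite signed measure on $X$ with vanishing mass and first moment. Indeed, $K$ is continuous and $\rho$ has full support, so we may approximate weakly by measures with bounded densities and bounded total variation, and then correct the two moments by affine densities tending to zero. Therefore the kernel
\[
Q(x,y)-K(x,y)=-K(\delta_x-\pi_x,\delta_y-\pi_y)
\]
is positive semidefinite on $X$, and it has a factorization \eqref{eq:factor}. Finally, \eqref{eq:pair_super} and \eqref{eq:Q} give
\[
\frac{\|h(y)-h(y')\|^2}{|y-y'|^2}=Q[y,y';y,y']-K[y,y';y,y']\leq C.\qedhere
\]
\end{proof}

\begin{defn}[Tame set of types]
A set $A\subset\Lambda$ is \emph{tame} if $K[a,a';y,y']$ is bounded above as $a\neq a'$ range over $A$ and $y\neq y'$ range over $X$.
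\end{defn}

The closure of a tame set is tame, since $K$ is continuous. By \eqref{eq:Q} and Lemma \ref{lem:second}, \emph{the set $X$ is tame}.

\subsection{The Fredholm property and analytic arcs of optimal links}
\label{subsec:Fredholm}

Call a sequence $(y_j)$ in $X$ \emph{admissible} if it is strictly monotone, or if it is constant and equal to an atom of $\rho$. Let $y_\infty$ be its limit. By Lemma \ref{lem:pair_super}, the limit
\[
f_a^\infty:=\lim_{j\to\infty}f_{a,y_j}
\]
exists in $L^1(Z)$ for every $a\in\Lambda$, and it is nondecreasing in $a$. By continuity, it maximizes $\Psi(a,y_\infty,\cdot)$.

\begin{lem}[Spectral gap for limits of slices]
\label{lem:limit}
Let $A\subset\Lambda$ be tame and let $(y_j)$ be admissible. Then $a\mapsto f_a^\infty$ is Lipschitz from $A$ to $L^1(Z)$, and $R(a,y_\infty,f_a^\infty)<1$ at every non-isolated point $a$ of $A$.
\end{lem}

\begin{proof}
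If the sequence is constant, then \eqref{eq:biLip} gives the Lipschitz constant $C/\rho(\{y_\infty\})$. Otherwise, apply \eqref{eq:pair_super} with $\{y',y\}=\{y_j,y_{j+1}\}$. Written without division by $a-a'$, the estimate in the proof of Lemma \ref{lem:pair_super} reads
\begin{equation}
\label{eq:sharp}
c\int(f_{a,y'}-f_{a',y})_+\leq(a-a')\,K[a,a';y,y'].
\end{equation}
For $a'<a$ in $A$, the last factor is bounded by tameness. Letting $j\to\infty$ in \eqref{eq:sharp} gives the Lipschitz bound.

Now let $a_n\in A\setminus\{a\}$ tend to $a$, and put
\[
\psi_n:=\frac{f_{a_n}^\infty-f_a^\infty}{a_n-a}\geq0.
\]
The integrals $\int\psi_n$ are bounded. By the mean value theorem,
\[
f_{a_n}^\infty-f_a^\infty=w_n\big(I'(f_{a_n}^\infty)-I'(f_a^\infty)\big),
\]
where $c\leq w_n\leq1$ and $w_n\to w_{f_a^\infty}$ in $L^1$. The polynomial $F$ has nonnegative coefficients. Its increment between the triples $(a_n,y_\infty,f_{a_n}^\infty)$ and $(a,y_\infty,f_a^\infty)$ is therefore at least its linearization at the smaller triple. Let $L_n$ be the operator $L$ at that triple. For some ordered edge $\mathbf v$, another edge contains $v_1$ but not $v_2$. By \eqref{eq:biLip}, the increment of the link thus contributes at least $c|a_n-a|$ at every point. Equation \eqref{eq:EL_pair} gives
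\[
\psi_n\geq w_nL_n\psi_n+c.
\]
By Lemma \ref{lem:Schur} \eqref{item:Schur1}, the norms of $w_n^{1/2}L_nw_n^{1/2}$ are at most a constant less than $1$. They converge to $R(a,y_\infty,f_a^\infty)$.
\end{proof}

\begin{lem}[Uniform gap and uniform convergence]
\label{lem:uniform}
Let $A\subset\Lambda$ be tame, and let $a_n\in A$ converge strictly monotonically to $a\in A$. Then
\[
\esssup_{y\in X}R(a,y,f_{a,y})<1\quad\text{and}\quad\|g_{a_n}-g_a\|_\infty\to0.
\]
\end{lem}

\begin{proof}
If $Y_1\supset Y_2\supset\cdots$ are subsets of $X$ of positive measure, then there is an admissible sequence with $y_j\in Y_j$. Indeed, if some $Y_j$ is finite, then the sets have an atom in common. Otherwise we choose distinct points and pass to a monotone subsequence.

If the first assertion fails, apply this observation to $Y_j=\{y:R(a,y,f_{a,y})>1-1/j\}$. Continuity of $R$ gives $R(a,y_\infty,f_a^\infty)\geq1$, contrary to Lemma \ref{lem:limit}.

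The functions $d_n(y):=\|f_{a_n,y}-f_{a,y}\|_1$ are nonincreasing in $n$. Suppose that $\|d_n\|_\infty>\delta>0$ for all $n$, and take $Y_j=\{d_j>\delta\}$. Then $d_n(y_j)>\delta$ for $j\geq n$, so $\|f_{a_n}^\infty-f_a^\infty\|_1\geq\delta$ for all $n$. This again contradicts Lemma \ref{lem:limit}. Hence $\|d_n\|_\infty\to0$. By \eqref{eq:intersection}, each copy of the link in $D$ involves at most one of the fixed variables. Equation \eqref{eq:EL_link} therefore gives $\|g_{a_n}-g_a\|_\infty\leq C\|d_n\|_\infty$.
\end{proof}

The last step of the next proof is a Lyapunov--Schmidt reduction for an analytic gradient map whose derivative is Fredholm of index zero. For this technique, see Simon \cite{Simon} and, on general Banach spaces, Feehan and Maridakis \cite[Section 2.3]{FM}.

\begin{prop}[Analytic arcs through limit points of tame sets]
\label{prop:arc}
Let $a$ be a non-isolated point of a tame set. Then $\Lambda$ contains an open interval around $a$ on which $s\mapsto g_s$ is an analytic map into $L^\infty(X^{r-1})$.
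\end{prop}

\begin{proof}
Choose $a_n\to a$ as in Lemma \ref{lem:uniform}. Let $\sX$ be the Banach space of symmetric functions in $L^\infty(X^{r-1})$. The functional $\Phi$ and the map
\[
\sM(g):=I'(g)-\beta D(g)\in\sX
\]
are analytic near $g_a\in\sX$. Since $-r\sM$ is the $L^2$ gradient of $\Phi$, the operator $\sM'(g_a)$ is symmetric for the $L^2$ pairing.

\smallskip
\emph{Step 1: The operator $\sM'(g_a)$ is Fredholm of index zero.}
In the derivative of $D$, the differentiated edge meets $e(\mathbf v)$ either in $\{v_1\}$ or in $\{v_1,v_{i+1}\}$ for one index $i$. Accordingly,
\[
g_a(1-g_a)\,\sM'(g_a)=\id-B,\qquad B=B_0+B_1+\cdots+B_{r-1}.
\]
Here $B_0$ belongs to the class $\sK$ of integral operators on $X^{r-1}$ with bounded kernel. For $i\geq1$, the operator $B_i$ keeps the $i$-th variable fixed, say at $y$, and acts in the other variables as $w_fL_{a,y,f}$ with $f=f_{a,y}$. We regard these operators on all of $L^\infty(X^{r-1})$. After symmetrizing the kernel of $B_0$, the sum $B$ commutes with permutations of the coordinates.

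Call an operator \emph{$i$-partial} if it keeps the $i$-th variable fixed and integrates the others against a bounded kernel. By Fubini's theorem, $\sK$ is stable under composition on either side with partial operators. Moreover, the product of an $i$-partial and a $j$-partial operator lies in $\sK$ when $i\neq j$. Let $0\leq\theta\leq1$. By Lemmas \ref{lem:uniform} and \ref{lem:Schur} \eqref{item:Schur2}, each $\id-\theta B_i$ with $i\geq1$ has an inverse equal to $\id$ plus an $i$-partial operator. Expanding the product below, we conclude that
\[
\id-\theta B=(\id-\theta B_1)\cdots(\id-\theta B_{r-1})(\id-N_\theta),\quad\text{with }N_\theta\in\sK.
\]
The operator $N_\theta$ is compact on $L^2$ and bounded from $L^2$ to $L^\infty$, so $N_\theta^2$ is compact on $L^\infty$. Thus $\id+N_\theta$ inverts $\id-N_\theta$ modulo compact operators, and $\id-\theta B$ is Fredholm. It commutes with the projection onto $\sX$, so its restriction to $\sX$ is also Fredholm. The index of that restriction is independent of $\theta$, and hence is zero.

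\smallskip
\emph{Step 2: The kernel is spanned by a positive function.}
The functions $\varphi_n:=|g_{a_n}-g_a|/\|g_{a_n}-g_a\|_\infty$ obey $\sM'(g_a)\varphi_n\to0$ in $\sX$, because $g_{a_n}-g_a$ has constant sign and tends to zero uniformly. By Step 1, a subsequence converges in $\sX$ to an element $\varphi_0\geq0$ of the kernel with norm $1$. By \eqref{eq:comparison}, we have $\varphi_0\geq c\int\varphi_0>0$.

Let $\varphi$ be any element of the kernel, and let $s$ be the least number for which $\chi:=s\varphi_0-\varphi\geq0$. The equation $\chi=B\chi$ implies \eqref{eq:conditional} for $\chi$, and so $\chi\geq c\int\chi$. Minimality of $s$ forces $\chi=0$. Thus the kernel is $\RR\varphi_0$. By symmetry and Step 1, the range is the orthogonal complement of $\varphi_0$ in $\sX$.

\smallskip
\emph{Step 3: Reduction to one dimension.}
The constant function $1$ is not in the range, and $T'(g_a)\varphi_0>0$. Hence the analytic map
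\[
(g,\mu)\mapsto(\sM(g)-\mu,\ T(g))\in\sX\times\RR
\]
has invertible derivative at $(g_a,0)\in\sX\times\RR$. Let $(\gamma(s),\mu(s))$ be the image of $(0,s)$ under its analytic local inverse. By Lemma \ref{lem:uniform}, we have $\gamma(a_n)=g_{a_n}$ for large $n$. The analytic function $\Phi(\gamma(s))$ equals $\sup\Phi$ at these points, and hence for all $s$ near $a$. Therefore $\gamma(s)$ is optimal, that is, $s\in\Lambda$ and $\gamma(s)=g_s$.
\end{proof}

\subsection{Continuation of the spectral gap and finiteness of the number of blocks}
\label{subsec:continuation}

It remains to show that tameness persists along an arc, even where the arc leaves $X$.

\begin{prop}[Tameness along analytic arcs]
\label{prop:continuation}
Let $a_*$ be an accumulation point of $X$. Let $J\subset\Lambda$ be an open interval containing $a_*$ on which $a\mapsto g_a$ is analytic into $L^\infty$. Then $J$ is tame.
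\end{prop}

\begin{proof}
The maps $\Psi$ and $F$ are analytic for $a,b\in J$ and symmetric $f\in L^\infty(Z)$ bounded away from $0$ and $1$. For a signed measure $\nu$ with bounded density, Lemma \ref{lem:slices} shows that
\begin{equation}
\label{eq:Kanalytic}
K(a,\nu)=\int\Psi(a,y,g_a(y,\cdot))\,d\nu(y)
\end{equation}
is analytic in $a\in J$. In particular, $Q$ is analytic on $J\times J$.

\smallskip
\emph{Step 1: A local analytic factorization.}
Choose $a_n\in X$ converging strictly monotonically to $a_*$. By Lemma \ref{lem:pair_super}, the functions $f_{a_n,a_l}$ converge in $L^1$ to a function $f_*$ as $n,l\to\infty$. Apply Lemma \ref{lem:limit} with $A=X$ and $y_j=a_j$. It gives $f_*=\lim_nf_{a_n}^\infty=f_{a_*}^\infty$ and $R(a_*,a_*,f_*)<1$. By \eqref{eq:upgrade}, the convergence $f_{a_n,a_l}\to f_*$ also holds in $L^\infty$.

By Lemma \ref{lem:Schur} \eqref{item:Schur2} and the implicit function theorem, equation \eqref{eq:EL_pair} has a locally unique analytic solution $f(a,b)$ near $(a_*,a_*,f_*)$. It obeys $f(a_n,a_l)=f_{a_n,a_l}$ for large $n,l$. By \eqref{eq:factor} and Lemma \ref{lem:Gram}, there is an analytic map $\hat h$ near $a_*$ with $\hat h(a_n)=h(a_n)$ for large $n$ and
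\begin{equation}
\label{eq:branch}
Q(a,b)-\Psi(a,b,f(a,b))=\langle\hat h(a),\hat h(b)\rangle.
\end{equation}
We do not need $f(a,b)$ to be a maximizer at other points $(a,b)$.

Let $J'\subset J$ be the largest open interval containing $a_*$ with the following two properties. The map $\hat h$ continues analytically to $J'$. The germ $f$ continues analytically along the diagonal of $J'\times J'$, as a solution of \eqref{eq:EL_pair} with $R(a,a,f(a,a))<1$. Identity \eqref{eq:branch} persists near this diagonal.

\smallskip
\emph{Step 2: Uniform estimates on $J'$.}
All expressions in this step are evaluated at a point $(a,a)$ with $a\in J'$. By \eqref{eq:biLip}, we have $dg_a/da\geq c$. As in the proof of Lemma \ref{lem:limit}, this implies $\partial_aF\geq c$ and $\partial_bF\geq c$. Differentiating \eqref{eq:EL_pair}, we see that $\psi:=\partial_af$ obeys
\begin{equation}
\label{eq:psi}
\psi=w_fL_{a,a,f}\,\psi+\beta w_f\,\partial_aF.
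\end{equation}
Since $R<1$, Lemma \ref{lem:Schur} \eqref{item:Schur2} gives $\psi\geq0$. The derivative of $\Psi$ in $f$ vanishes on solutions of \eqref{eq:EL_pair}, and so
\[
\partial_a\partial_b\big(\Psi(a,b,f(a,b))\big)
=(\partial_a\partial_b\Psi)+r(r-1)\beta\int\psi\,\partial_bF\geq c\int\psi.
\]
Here we used $(\partial_a\partial_b\Psi)\geq0$, which holds because all coefficients of the polynomial part of $\Psi$ are nonnegative. Now \eqref{eq:branch} and \eqref{eq:Q} yield
\begin{equation}
\label{eq:apriori}
c\int\psi+\|\hat h'(a)\|^2\leq\partial_a\partial_bQ\leq C.
\end{equation}
The same argument applies to $\partial_bf$. Thus $\hat h$ is Lipschitz on $J'$, and $a\mapsto f(a,a)$ is Lipschitz from $J'$ to $L^1(Z)$. By \eqref{eq:psi}, \eqref{eq:apriori}, and Lemma \ref{lem:Schur} \eqref{item:Schur1},
\begin{equation}
\label{eq:gap}
R(a,a,f(a,a))\leq1-c,\quad\forall\,a\in J'.
\end{equation}

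\smallskip
\emph{Step 3: The interval $J'$ equals $J$.}
Suppose that an endpoint $\alpha$ of $J'$ lies in $J$. By Step 2 and \eqref{eq:upgrade}, the functions $f(a,a)$ converge in $L^\infty$ as $a\to\alpha$. The limit solves \eqref{eq:EL_pair} at $(\alpha,\alpha)$, and it obeys \eqref{eq:gap}. The implicit function theorem gives an analytic solution $\tilde f$ on a square $J''\times J''$ centered at $(\alpha,\alpha)$, with $R<1$ there. By local uniqueness, $\tilde f$ agrees with $f$ near $(a,a)$ when $a\in J'$ is close to $\alpha$.

Both sides of \eqref{eq:branch}, with $\tilde f$ in place of $f$, are analytic on the connected set $(J'\cap J'')^2$. Hence they agree there. Lemma \ref{lem:Gram} then continues $\hat h$ past $\alpha$, contrary to the maximality of $J'$.

\smallskip
\emph{Step 4: Tameness.}
Let $\nu$ have bounded density. By \eqref{eq:Kanalytic}, the function
\[
J\ni a\mapsto\int\big(Q(a,y)-K(a,y)-\langle\hat h(a),h(y)\rangle\big)\,d\nu(y)
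\]
is analytic. It vanishes at $a_n$ for large $n$ by \eqref{eq:factor}, and so it vanishes identically. The integrand is continuous in $y$ and $\rho$ has full support. Therefore
\[
K(a,y)=Q(a,y)-\langle\hat h(a),h(y)\rangle,\quad\forall\,(a,y)\in J\times X.
\]
Both $\hat h$ and $h$ are Lipschitz, so \eqref{eq:Q} shows that $J$ is tame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We have supposed that the compact set $X$ is infinite, so it has an accumulation point $a_*$. Since $X$ is tame, Proposition \ref{prop:arc} gives an open interval in $\Lambda$ around $a_*$ on which $a\mapsto g_a$ is analytic. Let $J$ be the union of all such intervals. It is bounded, and its closure lies in the compact set $\Lambda$. By Proposition \ref{prop:continuation}, the closure of $J$ is tame. Proposition \ref{prop:arc}, applied at $\sup J$, extends the analytic arc beyond $\sup J$. This is a contradiction. Hence $X$ is finite and $W$ is a block model.
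\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:structure}]
We obtained \eqref{eq:rate} in Section \ref{subsec:links}. Let $\Sigma\subset[0,1]^l$ be the set of vectors $(t(H_j,W))_{j\leq l}$, as $W$ ranges over the minimizers. By Proposition \ref{prop:LDP}, the distance from $(t(H_j,G_n))_{j\leq l}$ to $\Sigma$ tends to zero in probability. Choose minimizers $U_1,\ldots,U_N$ whose vectors form an $\eps/2$-net in $\Sigma$. By Theorem \ref{thm:finite}, they are block models.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARW} J. Alvarado, J. Ramon, and Y. Wang, \emph{Constrained multi-relational graphons with maximum entropy}, arXiv:2607.22383.

\bibitem{BP} G. Blekherman and S. Patel, \emph{Threshold graphs maximize homomorphism densities}, arXiv:2002.12117.

\bibitem{Chatterjee} S. Chatterjee, \emph{An introduction to large deviations for random graphs}, Bull. Amer. Math. Soc. \textbf{53} (2016), 617--642.

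\bibitem{CD} S. Chatterjee and A. Dembo, \emph{Nonlinear large deviations}, Adv. Math. \textbf{299} (2016), 396--450.

\bibitem{CV} S. Chatterjee and S. R. S. Varadhan, \emph{The large deviation principle for the Erd\H{o}s--R\'enyi random graph}, European J. Combin. \textbf{32} (2011), 1000--1017.

\bibitem{CDP} N. A. Cook, A. Dembo, and H. T. Pham, \emph{Regularity method and large deviation principles for the Erd\H{o}s--R\'enyi hypergraph}, Duke Math. J. \textbf{173} (2024), 873--946.

\bibitem{CN} N. A. Cook and N. Nguyen, \emph{Upper tails for homomorphism counts in sparse random hypergraphs}, arXiv:2509.26569.

\bibitem{Deimling} K. Deimling, \emph{Nonlinear functional analysis}, Springer, Berlin, 1985.

\bibitem{ES} G. Elek and B. Szegedy, \emph{A measure-theoretic approach to the theory of dense hypergraphs}, Adv. Math. \textbf{231} (2012), 1731--1772.

\bibitem{FM} P. M. N. Feehan and M. Maridakis, \emph{{\L}ojasiewicz--Simon gradient inequalities for analytic and Morse--Bott functions on Banach spaces}, J. Reine Angew. Math. \textbf{765} (2020), 35--67.

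\bibitem{Finner} H. Finner, \emph{A generalization of H\"older's inequality and some probability inequalities}, Ann. Probab. \textbf{20} (1992), 1893--1901.

\bibitem{FS} F. Finster and D. Schiefeneder, \emph{On the support of minimizers of causal variational principles}, Arch. Ration. Mech. Anal. \textbf{210} (2013), 321--364.

\bibitem{Kallenberg} O. Kallenberg, \emph{Probabilistic symmetries and invariance principles}, Springer, New York, 2005.

\bibitem{KRRS1} R. Kenyon, C. Radin, K. Ren, and L. Sadun, \emph{Multipodal structure and phase transitions in large constrained graphs}, J. Stat. Phys. \textbf{168} (2017), 233--258.

\bibitem{KRRS2} R. Kenyon, C. Radin, K. Ren, and L. Sadun, \emph{Bipodal structure in oversaturated random graphs}, Int. Math. Res. Not. (2018); arXiv:1509.05370.

\bibitem{LIKNY} S. Lim, S. Im, T. Kim, K. Nam, and H. Yang, \emph{Bipodal optimizers in the upper-tail variational problem for regular subgraph densities}, arXiv:2609.15222.

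\bibitem{LiuZhao} Y. P. Liu and Y. Zhao, \emph{On the upper tail problem for random hypergraphs}, Random Structures Algorithms \textbf{58} (2021); arXiv:1910.02916.

\bibitem{LZ} E. Lubetzky and Y. Zhao, \emph{On replica symmetry of large deviations in random graphs}, Random Structures Algorithms \textbf{47} (2015), 109--146.

\bibitem{Morgan} F. Morgan, \emph{On finiteness of the number of stable minimal hypersurfaces with a fixed boundary}, Indiana Univ. Math. J. \textbf{35} (1986), 779--833.

\bibitem{RS} C. Radin and L. Sadun, \emph{Emergence in graphs with near-extreme constraints}, arXiv:2411.14556.

\bibitem{Simon} L. Simon, \emph{Asymptotics for a class of nonlinear evolution equations, with applications to geometric problems}, Ann. of Math. (2) \textbf{118} (1983), 525--571.

\bibitem{Tomi} F. Tomi, \emph{On the local uniqueness of the problem of least area}, Arch. Ration. Mech. Anal. \textbf{52} (1973), 312--318.

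\bibitem{Topkis} D. M. Topkis, \emph{Minimizing a submodular function on a lattice}, Oper. Res. \textbf{26} (1978), 305--321.

\end{thebibliography}

\end{document}
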